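\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HM}{\mathcal{H}^{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem*{repmain}{Theorem \ref{thm-main}}
\newtheorem*{reptwins}{Theorem \ref{thm-twins}}
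\newtheorem*{repzariski}{Theorem \ref{thm-zariski}}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem{eg}{Example}
\theoremstyle{remark}
\newtheorem{rk}{Remark}

\begin{document}

\title{Invisible Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth complex projective varieties whose fundamental group is
infinite and has no non-trivial finite quotient. Their Morita cohomology, over
any commutative ring, is that of a simply connected space. From them we obtain
an irreducible plane curve whose complement has infinite fundamental group and
finite \'etale fundamental group. This answers Zariski's question on residual
finiteness in the negative.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the fundamental group of a smooth projective variety
can be infinite without being detected by any local system of finite rank.

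Our starting point is Holstein's \emph{Morita cohomology} $\HM(X)$, the
dg-category of $\infty$-local systems of perfect complexes on a space $X$
\cite{Holstein}. If $X$ is simply connected and the coefficients form a field,
this category is generated by the constant local system. The last example of
\cite{Holstein}, the classifying space of Higman's group, shows that a space
with infinite fundamental group can behave in the same way. For a finite complex
this happens exactly when the fundamental group has no non-trivial finite
quotient. We call such a group \emph{invisible}.

A principal purpose of non-abelian cohomology is to study the topology of
projective varieties \cite{Simpson, KPT}, so one wants to know whether invisible
groups occur there. Equivalently, must a smooth complex projective variety with
trivial \'etale fundamental group be simply connected? We show that the answer
is no.

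\begin{repmain}
In every dimension $l \geq 2$ there is a smooth complex projective variety $X$
such that $\pi_1(X)$ is infinite and has no non-trivial finite quotient.
Moreover $\pi_1(X)$ is torsion-free with a finite classifying space, and the
universal cover of $X$ is Stein.
\end{repmain}

The construction begins with a lattice in $O(n,2)$ that is generated by
reflections in disjoint mirrors. The quotient of the symmetric domain is a simply
connected variety, with an orbifold structure of order $2$ along a smooth
divisor. We replace $2$ by a suitable odd number. The new orbifold is still
non-positively curved, so its fundamental group is infinite. On the other hand a
theorem of Raghunathan forces its local groups, which generate, to die in every
finite quotient.

It follows that simple connectivity of a projective surface cannot be read off
from its Morita cohomology or from its \'etale homotopy type.

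\begin{reptwins}
There are smooth projective surfaces $S$ and $S'$, with $\pi_1(S)$ infinite and
$\pi_1(S')$ trivial, and a continuous map $S \to S'$ which induces an equivalence
on Morita cohomology over every commutative ring and on profinite homotopy types.
\end{reptwins}

We then turn to Zariski's question whether the fundamental group of the
complement of a plane curve is always residually finite.

\begin{repzariski}
There is an irreducible curve $C \subset \PP^2$ such that
$\pi_1(\PP^2 \setminus C)$ is infinite and has finite profinite completion.
\end{repzariski}

The link between the two questions is Theorem \ref{thm-central}. It concerns the
space of transverse pairs of sufficiently ample curves on an arbitrary smooth
projective surface, and says that the monodromy of the framed intersection points
has central kernel.

\subsection*{Relation to other work}

The first projective varieties whose fundamental groups are not residually finite
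are due to Toledo \cite{Toledo}. Further examples were found by Catanese and
Koll\'ar and by Nori, see \cite{CK} and \cite[Chapter 8]{ABCKT}. All these groups
have infinite linear quotients, and it is noted in \cite{BKT} that the same held
for every infinite projective group then known. For Zariski's question see
\cite[Chapter VIII]{Zariski} and the survey \cite{Libgober}. We do not know of an
earlier answer to either question.

The idea of applying Raghunathan's theorem \cite{Raghunathan} to the link of a
totally geodesic divisor is Toledo's. What we add is the use of a reflection
group, which allows us to change the order along the divisor so that no map to
the original lattice survives. Increasing a cone angle goes back to Gromov and
Thurston \cite{GT}. Lemma \ref{lemma-cat} is a variant of Gromov's lemma on
ramified covers \cite[4.4]{Gromov}, and is proved by the subdivision method also
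used by Allcock \cite{Allcock}. Our passage from orbifolds to projective
manifolds adapts the construction of nilpotent K\"ahler groups by Campana
\cite{Campana} and by Carlson and Toledo \cite{CT}.

The closest relatives of Theorem \ref{thm-central} concern branch curves of
generic projections. Moishezon and Teicher \cite{MT} found virtually solvable
groups in examples, and Liedtke \cite{Liedtke} studied the monodromy in a wreath
product. Auroux, Donaldson, Katzarkov and Yotov \cite{ADKY} studied the quotient
in which meridians with disjoint monodromy are made to commute. We work with a
different hypersurface, for which such commutation can be proved. The
corresponding discriminant for a curve was considered by Dolgachev and Libgober
\cite{DL}.

\subsection*{Outline}

Section \ref{sect-prelim} relates invisible groups to Morita cohomology and states
the results we quote. We construct the reflection group in \ref{sect-reflection},
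change the cone angle in \ref{sect-angle} and obtain projective varieties in
\ref{sect-projective}. Section \ref{sect-plane} treats discriminants and plane
curves. Section \ref{sect-eg} contains some examples.

\section{Preliminaries}\label{sect-prelim}

\subsection{Notation and conventions}

Varieties are defined over $\C$, and $\pi_1$ is the topological fundamental group.
We write $\widehat G$ for the profinite completion of $G$. Thus the \'etale
fundamental group of $X$ is $\widehat{\pi_1(X)}$.

A \emph{meridian} of an irreducible divisor in a smooth variety is a small
positive loop around one of its smooth points, joined to the base point. All
meridians of the divisor are conjugate, and filling in the divisor kills exactly
the subgroup they generate. Removing a closed subvariety of codimension at least
$2$ from a smooth variety does not change $\pi_1$.

For a commutative ring $k$ we write $\HM(X;k)$ for the category of
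$\infty$-local systems of perfect complexes of $k$-modules, as in
\cite[Section 4]{Holstein}. For connected $X$ an object with fiber $M$ is a map
$X \to B\Aut(M)$, where $\Aut(M)$ is the space of self-equivalences of $M$.

\subsection{Invisible groups}

\begin{defn}
A group is \emph{invisible} if it has no non-trivial finite quotient, or
equivalently no proper subgroup of finite index.
\end{defn}

A finitely generated invisible group is perfect. If $\widehat E$ is finite, then
the kernel of $E \to \widehat E$ is an invisible subgroup of finite index.

\begin{lemma}\label{lemma-schur}
Let $E$ be a group with finite abelianization and let $Z \subset E$ be a central
subgroup. If $\widehat{E/Z}$ is finite then so is $\widehat E$.
\end{lemma}
\begin{proof}
In the finite quotients of $E$ the center has bounded index. By Schur's theorem
their commutator subgroups have bounded order. So do their abelianizations.
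\end{proof}

The next statement is a derived form of an observation of Malcev and Grothendieck
\cite{Grothendieck}.

\begin{propn}\label{propn-morita}
For a connected finite CW complex $X$ the following are equivalent.
\begin{enumerate}
\item The group $\pi_1(X)$ is invisible.
\item There is a map from $X$ to a simply connected space which induces an
equivalence on $\HM(-;k)$ for every commutative ring $k$.
\item The constant local system generates $\HM(X;\C)$ under shifts, cones and
retracts.
\end{enumerate}
In this case the map in \textup{(2)} can be taken to be the plus construction
$X \to X^+$.
\end{propn}
\begin{proof}
Assume (1). Then $\pi_1(X)$ is perfect, so $X^+$ is simply connected. The map
$X \to X^+$ has acyclic fibers, hence pullback of local systems is fully faithful.

A map $X \to B\Aut(M)$ factors through $X^+$ if the homomorphism from $\pi_1(X)$
to the units of $H_0\End(M)$ is trivial. Since $\pi_1(X)$ is finitely presented,
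$M$ and this homomorphism are defined over a finitely generated subring of $k$.
Over that ring $H_0\End(M)$ is a finite algebra. By Krull's intersection theorem
it embeds in the product of its quotients by powers of maximal ideals, and these
are finite rings. So the homomorphism is trivial and (2) holds.

Assume (2). Then the homology local systems of any object of $\HM(X;\C)$ are
constant, and (3) follows by truncation. Finally (3) implies that all finite
dimensional complex representations of $\pi_1(X)$ are unipotent, which gives (1).
\end{proof}

\subsection{Lattices}

We use two theorems on lattices in orthogonal groups. The first is a case of the
normal subgroup theorem of Margulis \cite[Chapter IV]{Margulis}.

\begin{thm}\label{thm-margulis}
For $n \geq 3$ every infinite normal subgroup of a lattice in $SO_0(n,2)$ has
finite index.
\end{thm}

\begin{thm}\label{thm-raghunathan}
Let $q$ be a quadratic form of odd dimension $j+2 \geq 9$ over $\Q(\sqrt 2)$,
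which has signature $(j,2)$ at one real place and is definite at the other. Let
$\Lambda$ be an arithmetic subgroup of $SO(q)$ contained in $J = SO_0(j,2)$, and
let $\widetilde\Lambda$ be its preimage in the universal cover of $J$. Then some
finite index subgroup of $\pi_1(J)$ maps trivially to every finite quotient of
$\widetilde\Lambda$.
\end{thm}

This is Raghunathan's theorem \cite{Raghunathan}, as used in \cite{Toledo}. It
also follows from Deligne's argument \cite{Deligne}, given the congruence subgroup
property for these spin groups \cite{Kneser} and the finiteness of the metaplectic
kernel \cite{PR}.

\subsection{Non-positive curvature}\label{sect-curvature}

Call a geodesic triangle in a metric space \emph{thin} if each of its Alexandrov
angles is at most the corresponding angle of the Euclidean triangle with the same
side lengths. We need the following facts from \cite{BH}.

\begin{enumerate}
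\item[(a)] A geodesic space is CAT(0) if and only if all its triangles are thin
(II.1.7).
\item[(b)] If a geodesic from a vertex to the opposite side splits a triangle into
two thin triangles, then the triangle is thin (II.4.10). The splitting geodesic is
then no longer than the corresponding Euclidean segment (I.2.16).
\item[(c)] A triangle in a locally CAT(0) space is thin if it is swept out by a
continuous family of geodesics from a vertex to the opposite side (II.4.9).
\item[(d)] A compact connected orbifold whose charts carry compatible locally
CAT(0) length metrics is developable. Its universal cover is a proper CAT(0)
space, in particular it is contractible (III.$\mathcal G$.2.15 and II.4.1).
\end{enumerate}

\subsection{General sections and general fibers}

The first result below is the Lefschetz theorem for quasi-projective varieties,
see \cite[Part II, 1.2 and 5.1]{GM}. The second is a case of
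\cite[Lemma 1.5]{Nori}.

\begin{thm}\label{thm-lefschetz}
Let $Q \subset \PP^N$ be smooth, connected and locally closed. If $X$ is a general
linear section of $Q$ of dimension at least $2$, then $X$ is connected and
$\pi_1(X) \cong \pi_1(Q)$.
\end{thm}

\begin{lemma}\label{lemma-nori}
Let $\Omega \to B$ be a smooth morphism of smooth connected varieties, with
connected general fiber $F$. If the complement of its image has codimension at
least $2$, then $\pi_1(F) \to \pi_1(\Omega) \to \pi_1(B) \to 1$ is exact.
\end{lemma}

\section{Invisible projective groups}

\subsection{A reflection group}\label{sect-reflection}

Fix an even integer $n \geq 8$ and consider the form
\[ q = x_1^2 + \dots + x_n^2 - \sqrt 2\,(x_{n+1}^2 + x_{n+2}^2). \]
Its Galois conjugate is definite, so $O(q,\Z[\sqrt 2])$ is a cocompact lattice in
$O(n,2)$. Let $\DD$ be one of the two components of the space of oriented negative
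definite planes in $\R^{n+2}$. This is a Hermitian symmetric domain of complex
dimension $n$. The subgroup $O^+ \subset O(n,2)$ preserving it acts by holomorphic
isometries.

The reflection in a vector $v$ lies in $O^+$ exactly if $q(v) > 0$. Its fixed
locus in $\DD$ then consists of the planes in $v^\perp$. This is a totally geodesic
divisor, the \emph{mirror} of the reflection.

Let $r_0$ be the reflection changing the sign of $x_1$, and put
\[ \Ga = \{ g \in O(q,\Z[\sqrt 2]) \cap O^+ \mid
   g \equiv 1 \text{ or } g \equiv r_0 \pmod 3 \}. \]
The elements congruent to $1$ form a subgroup $\Ga_0 \subset SO_0(n,2)$ of index
$2$ in $\Ga$. It is torsion-free by Minkowski's lemma, since $3$ is prime in
$\Z[\sqrt 2]$. Let $W \subset \Ga$ be the subgroup generated by all reflections in
$\Ga$.

\begin{lemma}\label{lemma-mirrors}
Every non-trivial point stabilizer of $\Ga$ is generated by one reflection. In
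particular the mirrors of distinct reflections in $\Ga$ are disjoint. The subgroup
$W$ has finite index in $\Ga$.
\end{lemma}
\begin{proof}
A stabilizer is finite, so it embeds in $\Ga/\Ga_0$. If it is non-trivial it is
generated by an involution $g \equiv r_0$. The idempotent $(1-g)/2$ is integral at
$3$ and has rank one modulo $3$. Hence it has rank one, and $g$ is a reflection.

By the Borel density theorem some $g \in \Ga_0$ does not commute with $r_0$. Then
$r_0 g r_0 g^{-1}$ is a non-trivial element of $W \cap \Ga_0$. This normal subgroup
of the torsion-free lattice $\Ga_0$ is therefore infinite, and Theorem
\ref{thm-margulis} applies.
\end{proof}

Let $Y = W \backslash \DD$ and let $D \subset Y$ be the image of the mirrors. Near a
mirror the quotient map has the form $(u,w) \mapsto (u,w^2)$. So $Y$ is a compact
complex manifold and $D$ is a smooth divisor. We write $D_i$ for its components and
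$\ga_i \in \pi_1(Y \setminus D)$ for their meridians.

\begin{propn}\label{propn-pair}
The manifold $Y$ is projective and simply connected. There is an even integer
$\nu > 0$ such that all $\ga_i^\nu$ map trivially to every finite quotient of
$\pi_1(Y \setminus D)$.
\end{propn}
\begin{proof}
The manifold $(W \cap \Ga_0) \backslash \DD$ has ample canonical bundle, and $Y$ is
its quotient by an involution. So $Y$ is projective. As $\DD$ is simply connected,
$\pi_1(Y)$ is the quotient of $W$ by the subgroup generated by the point
stabilizers. This quotient is trivial.

Let $\De$ be a mirror over $D_i$, belonging to a vector $v$ defined over
$\Q(\sqrt 2)$. Let $J \cong SO_0(n-1,2)$ be the identity component of the stabilizer
of $v$, and put $\Lambda = W \cap J$. Theorem \ref{thm-raghunathan} applies to the
form on $v^\perp$ and to $\Lambda$.

By cocompactness the distances between distinct mirrors are bounded below. Hence,
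for $x \notin \De$ close to $\De$, the orbit $Jx$ meets no mirror. The orbit map
induces a homomorphism
\[ \widetilde\Lambda = \pi_1(\Lambda \backslash J) \to \pi_1(Y \setminus D). \]
Let $P \in \De$ be the point nearest to $x$. The subgroup $SO(2) \subset J$ rotating
the plane $P$ acts on $T_P\DD = \mathrm{Hom}(P,P^\perp)$ by scalars, with weight
$\pm 1$. So it moves $x$ once around $\De$, and its class in $\pi_1(J)$ maps to a
conjugate of $\ga_i^{\pm 2}$. By Theorem \ref{thm-raghunathan} a fixed non-zero power
of $\ga_i^2$ dies in all finite quotients. There are only finitely many $i$.
\end{proof}

\subsection{Changing the cone angle}\label{sect-angle}

\begin{defn}
Let $\cY_m$ be the complex orbifold with underlying space $Y$ whose charts near $D$
are the $m$-fold cyclic covers branched along $D$. Its orbifold fundamental group is
\[ G_m = \pi_1(Y \setminus D)/\langle\!\langle \ga_i^m \rangle\!\rangle . \]
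\end{defn}

Thus $G_2 = W$. For odd $m$ the charts of $\cY_m$ do not map to $\DD$, so we check
their curvature directly.

Fix a mirror $\De$, its reflection $r$ and a point $o \in \De$. Normal coordinates at
$o$ identify $\DD$ diffeomorphically with $T_o\De \times \C$, in such a way that
$r(u,w) = (u,-w)$. Write $\theta = \arg w$. On $\DD/r$ this angle is defined modulo
$\pi$. Let $Z$ be the $m$-fold cyclic cover of $\DD/r$ branched along $\De$, on which
$\theta$ is defined modulo $m\pi$. We regard $\De$ as a subset of $Z$.

We measure paths in $Z$ by the length of their images in $\DD/r$. This makes $Z$ a
proper geodesic space with an isometric action of $\Z/m$, and $Z \setminus \De$ is
locally isometric to $\DD$. Projecting a path in $Z \setminus \De$ to $\DD/r$ and
lifting it to $\DD$ gives its \emph{development}. The development of a geodesic is a
local geodesic in $\DD$, hence a geodesic.

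\begin{lemma}\label{lemma-cat}
If $m \geq 4$ then sufficiently small closed balls around $o$ in $Z$ are
\textup{CAT(0)}.
\end{lemma}
\begin{proof}
Let $p \in \De$ and $x \in Z$, and let $\tilde x \in \DD$ have the same image in
$\DD/r$ as $x$. The segment $[p,\tilde x]$ either lies in $\De$ or meets it only in
$p$. It therefore determines a unique path from $p$ to $x$, and this is the only
geodesic between these points. In particular $d(p,x) = d(p,\tilde x)$, and $\De$ is
convex in $Z$. In what follows (a)--(c) refer to \ref{sect-curvature}.

\emph{Step 1. Every triangle in $Z$ which meets $\De$ is thin.}
By (b) we may assume that a vertex $p$ lies in $\De$. Let $[x,y]$ be the opposite
side. Splitting once more, we may assume that either $y \in \De$ or $[x,y]$ is
disjoint from $\De$.

Suppose $y \in \De$. Distances to points of $\De$ are preserved by
$x \mapsto \tilde x$, so the triangle $(p,\tilde x,y)$ in $\DD$ has the same side
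lengths as ours, and the same angles at the vertices in $\De$. If $x \notin \De$, the
angles at $x$ and $\tilde x$ agree by local isometry. So the triangle is thin.

Now suppose that $[x,y]$ misses $\De$, and let $[\tilde x,\tilde y]$ be its
development. By (b) we may subdivide, and assume that
$\exp_p^{-1}[\tilde x,\tilde y]$ lies in an open half-space $O \subset T_p\DD$ whose
boundary contains $T_p\De$. The set $\exp_p O$ is simply connected and misses $\De$.
So there is a local isometry $\exp_p O \to Z$ over $\DD/r$ which takes
$[\tilde x,\tilde y]$ to $[x,y]$. Extended to $p$, it takes the triangle
$(p,\tilde x,\tilde y)$ to ours. It preserves the side lengths and the angles at
$\tilde x$ and $\tilde y$.

It remains to compare the angles at $p$. Consider the image under $\exp_p$ of the
plane sector spanned by the two sides. By the Gauss lemma its metric in polar
coordinates is $dR^2 + (1+o(1))R^2d\varphi^2$ as $R \to 0$. The sector maps to $Z$
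preserving lengths of paths, so the angle at $p$ in $Z$ is at most the angle in
$\DD$. This proves Step 1.

By (b) we now have, for $p \in \De$ and any point $z$ on a geodesic $[x,y]$,
\begin{equation}\label{eq-compare}
d(p,z) \leq |\bar p - \bar z|,
\end{equation}
where the right-hand side is measured in the Euclidean comparison triangle for
$(p,x,y)$. In particular the closed ball $B$ of radius $\epsilon$ around $o$ is
convex.

\emph{Step 2. For small $\epsilon$, the angle $\theta$ changes by less than $2\pi$
along any geodesic in $B \setminus \De$.}
Let $(u(t),w(t))$ be the development, with unit speed and length
$\ell \leq 2\epsilon$. Since $\De$ is totally geodesic, the geodesic equation gives
$|w''| \leq \kappa(|w|+|w'|)$, with a constant $\kappa$ that is uniform near $o$. Put
$a = \max|w'|$ and $b = \max|w|$.

If $\ell a < b$ then $w$ stays at distance less than $b$ from a number of modulus
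$b$. So it stays in an open half-plane. Otherwise $|w''| \leq \kappa(1+\ell)a$. For
small $\epsilon$ it follows that $w'$ stays at distance less than $a$ from a number
of modulus $a$. Then a real linear functional of $w$ is strictly increasing, so $w$
meets some line through $0$ at most once. In both cases $w$ avoids a ray from $0$,
as required.

\emph{Step 3. Geodesics in $B$ are unique.}
Let $c$ and $c'$ be geodesics from $x$ to $y$. Suppose that $c$ contains a point
$p \in \De$. The comparison triangle for $(p,x,y)$ is then degenerate, and
\eqref{eq-compare} shows that $c'$ contains $p$ too. So both geodesics equal
$[x,p] \cup [p,y]$.

Suppose that both avoid $\De$. The changes of $\theta$ along them agree modulo
$m\pi$. By Step 2 they differ by less than $4\pi$, so they are equal. Hence
developments of $c$ and $c'$ with the same starting point have the same end point.
These developments coincide, and so $c = c'$.

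Finally consider a triangle in $B$. Since $B$ is compact and uniquely geodesic, the
geodesics from a vertex to the opposite side vary continuously. If one of them meets
$\De$, the triangle is thin by Step 1 and (b). If none does, it is thin by (c),
applied in $Z \setminus \De$. We conclude by (a).
\end{proof}

\begin{thm}\label{thm-orbifold}
Let $m \geq 4$ be prime to $\nu$. Then $G_m$ is infinite and invisible, and the
universal cover $\widetilde\cY_m$ is a contractible Stein manifold.
\end{thm}
\begin{proof}
In a finite quotient of $G_m$ both $\ga_i^m$ and $\ga_i^\nu$ are trivial, hence so is
$\ga_i$. The quotient therefore factors through $\pi_1(Y) = 1$.

By Lemma \ref{lemma-cat} and \ref{sect-curvature}(d), $\widetilde\cY_m$ is a
contractible complex manifold with a proper CAT(0) metric. A contractible manifold
of positive dimension without boundary is not compact, so $G_m$ is infinite.

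Let $\phi$ be the square of the distance from a point of $\widetilde\cY_m$. It is a
continuous exhaustion with $\phi'' \geq 2$ along unit speed geodesics. Away from the
preimage of $D$ the metric is locally the K\"ahler metric $\omega_\DD$ of $\DD$.
Convex functions on a K\"ahler manifold are plurisubharmonic \cite{GW}. Applying this
to $\phi - \frac12 d(x,-)^2$ near each point $x$ of this open set, we find that
$i\partial\bar\partial\phi$ is bounded below there by a fixed positive multiple of
$\omega_\DD$.

Let $\omega$ be a K\"ahler form on $Y$. Its pullback to $\DD$ is bounded above by a
multiple of $\omega_\DD$. After rescaling $\omega$ we thus have
$i\partial\bar\partial\phi \geq \omega$ away from the preimage of $D$. As $\phi$ is
continuous, this inequality of currents extends across the divisor.

Let $s$ be the section defining $D$, and choose a Hermitian metric on
$\mathcal O(D)$. In an orbifold chart in which $D$ is given by $\zeta^m = 0$, the
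function $|s|^{2/m}$ is $|\zeta|^2$ times a smooth positive function. Its Levi form
is positive on the kernel of the semipositive form $\omega$. By compactness
$\omega + \delta\, i\partial\bar\partial |s|^{2/m}$ is positive on $\cY_m$ for small
$\delta > 0$. So $\phi + \delta|s|^{2/m}$ is a continuous strictly plurisubharmonic
exhaustion, and $\widetilde\cY_m$ is Stein by \cite{Narasimhan}.
\end{proof}

\subsection{Projective varieties}\label{sect-projective}

We remove the orbifold points and the torsion together, by using two coprime orders.

\begin{thm}\label{thm-main}
In every dimension $l \geq 2$ there is a smooth complex projective variety $X$ such
that $\pi_1(X)$ is infinite and has no non-trivial finite quotient. Moreover
$\pi_1(X)$ is torsion-free with a finite classifying space, and the universal cover
of $X$ is Stein.
\end{thm}
\begin{proof}
Take $n \geq l$. Choose a divisor $H$ on $Y$ such that $H$ and $H+D$ are ample. Then
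the $\Q$-divisor $H_m = H + \frac1m D$ is ample. Following \cite{Demazure}, consider
the finitely generated ring and the punctured cone
\[ R_m = \bigoplus_{j \geq 0} H^0(Y, \lfloor jH_m \rfloor), \qquad
   C_m = \Spec R_m \setminus \{0\}
       = \Spec_Y \bigoplus_{j \in \Z} \mathcal O(\lfloor jH_m \rfloor). \]
Where $D$ has local equation $y = 0$, the cone $C_m$ is given by $t^m = ys$, with $t$
of weight $1$ and $s$ invertible of weight $m$. So $C_m$ is smooth of dimension
$n+1$, the stabilizers of $\C^*$ have order $1$ or $m$, and the quotient orbifold is
$\cY_m$.

Choose coprime integers $m, m' \geq 4$, both prime to $\nu$. The diagonal action of
$\C^*$ on $C_m \times C_{m'}$ is free. So the quotient $Q$ is a smooth variety of
dimension $2n+1$, and it is a principal $\C^*$-bundle over $\cY_m \times \cY_{m'}$.
By Theorem \ref{thm-orbifold} this bundle becomes holomorphically trivial on the
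universal cover of the base. Hence
\[ \widetilde Q \cong \widetilde\cY_m \times \widetilde\cY_{m'} \times \C \]
is contractible and Stein, and $E = \pi_1(Q)$ is a central extension of
$G_m \times G_{m'}$ by $\Z$. The variety $Q$ retracts onto the associated circle
bundle, which is a closed aspherical manifold. So $E$ is torsion-free with a finite
classifying space.

The rational Euler class of the bundle is $\pm(H_m,-H_{m'})$, which is non-zero in
$H^2(Y \times Y;\Q)$. Since $H^1(Y;\Q) = 0$, the Gysin sequence gives
$H^1(Q;\Q) = 0$. By Lemma \ref{lemma-schur} the group $\widehat E$ is finite. So $E$
has an invisible subgroup $G$ of finite index.

Now $Q$ is open in the projective variety $\overline Q = \Proj(R_m \otimes R_{m'})$,
formed with the total grading. Its complement consists of two copies of $Y$. Embed
$\overline Q$ in a projective space and let $X_0$ be a general linear section of
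dimension $l$. As $l + n < 2n+1$, it is contained in $Q$. So $X_0$ is smooth and
projective, and $\pi_1(X_0) = E$ by Theorem \ref{thm-lefschetz}. Its universal cover
is a closed submanifold of $\widetilde Q$, hence Stein. We take $X$ to be the finite
\'etale cover of $X_0$ corresponding to $G$.
\end{proof}

\begin{thm}\label{thm-twins}
There are smooth projective surfaces $S$ and $S'$, with $\pi_1(S)$ infinite and
$\pi_1(S')$ trivial, and a continuous map $S \to S'$ which induces an equivalence on
Morita cohomology over every commutative ring and on profinite homotopy types.
\end{thm}
\begin{proof}
Take a threefold as in Theorem \ref{thm-main} with a very ample divisor $H$, and a
smooth surface $S_0 \in |jH|$. Then $\pi_1(S_0)$ is infinite and invisible, and
\[ K_{S_0}^2 = j^3H^3 + O(j^2), \qquad
   \chi(\mathcal O_{S_0}) = \tfrac16 j^3H^3 + O(j^2). \]
Persson \cite{Persson} shows that for some constant $c$ all pairs of positive
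integers with $2\chi - 6 \leq K^2 \leq 8\chi - c\chi^{2/3}$ are realized by simply
connected projective surfaces. So for large $j$ there is a simply connected surface
$S_0'$ with the same invariants as $S_0$.

Let $S$ and $S'$ be the blow-ups of $S_0$ and $S_0'$ in one point. Both have
$H_1 = 0$. Their intersection forms are odd, indefinite and unimodular, of the same
rank and signature, and are therefore isomorphic. The space $S^+$ is simply connected
and has the homology and the cohomology ring of $S$. By the theorem of Whitehead and
Milnor \cite{Milnor} we have $S^+ \simeq S'$.

The map $S \to S^+ \simeq S'$ induces an equivalence on Morita cohomology by
Proposition \ref{propn-morita}. It is acyclic, and both profinite fundamental groups
are trivial. So it is an equivalence of profinite homotopy types by
\cite[Theorem 4.3]{AM}.
\end{proof}

\section{Plane curves}\label{sect-plane}

\subsection{Complements of discriminants}

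In this subsection $S$ is any smooth connected projective surface. Let $L$ be a line
bundle such that $V = H^0(S,L)$ surjects onto the sections of $L$ over every subscheme
of length at most $20$. Any high power of an ample bundle will do. Put $d = L^2$.

Let $U \subset V^2$ be the set of pairs $(f,g)$ with $df \wedge dg \neq 0$ at every
common zero. Such a pair has $d$ common zeros. The complement $\Sigma$ of $U$ is an
irreducible cone, since it is the image of the irreducible variety of pairs with a
marked degenerate zero.

Let $\Fr \to S$ be the bundle whose fiber over $x$ is the set of bases of
$T_x^*S \otimes L_x$. The group $A = \pi_1(\Fr)$ is a central extension of $\pi_1(S)$
by a quotient of $\pi_1(GL_2(\C)) = \Z$. Each zero $x$ of a pair in $U$ gives a point
$(x,df,dg)$ of $\Fr$. So $U$ maps to the space of unordered configurations of $d$
points in $\Fr$, and we obtain the \emph{framed monodromy}
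\[ \mu \colon \pi_1(U) \to A \wr \Sym_d = A^d \rtimes \Sym_d. \]

\begin{thm}\label{thm-central}
The set $\Sigma$ is a hypersurface, and the kernel of $\mu$ is central in $\pi_1(U)$.
\end{thm}
\begin{proof}
We shall find a meridian $\ga$ of $\Sigma$ which commutes with $\ker\mu$. This is
enough, as $\ker\mu$ is normal and the conjugates of $\ga$ generate $\pi_1(U)$.

\emph{Step 1. Marking two zeros.}
Let $\cV$ be the variety of triples $(z,f,g)$, where $z \subset S$ is a subscheme of
length $2$ and $f,g \in H^0(I_zL)$ generate $I_zL$ near $z$. It is open in a vector
bundle over the Hilbert scheme, so it is smooth and connected. The map
$\cV \to V^2$ is a local isomorphism, because the part of the zero scheme near $z$
varies in a flat family of length $2$.

Let $\cV^\circ \subset \cV$ be the open set where $z$ is reduced, and let
$\cU \subset \cV^\circ$ be the preimage of $U$. Then $\cU$ is the covering of $U$
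given by a choice of two zeros, and it is connected. Taking $1$-jets makes
$\cV^\circ$ an affine bundle over the space of unordered pairs in $\Fr$ with distinct
images in $S$. So $\pi_1(\cV^\circ) = A \wr \Sym_2$. The map
\begin{equation}\label{eq-pairs}
\pi_1(\cU) \to \pi_1(\cV^\circ) = A \wr \Sym_2
\end{equation}
is surjective since $\cU$ is Zariski open, and it is the framed monodromy of the two
marked zeros. Its kernel $K$ contains $\ker\mu$.

\emph{Step 2. Reduction to a pencil.}
Let $\cL \to \cV$ be the vector bundle of quadruples $\la = (z,f,g,h)$ with
$h \in H^0(I_z^2L)$, and let $\cL^\circ$ be its restriction to $\cV^\circ$. By
Nakayama's lemma $(z,f+th,g)$ lies in $\cV$ for all $t \in \C$. Put
\[ \Omega = \{ (\la,t) \in \cL^\circ \times \C \mid (z,f+th,g) \in \cU \}. \]
This is a vector bundle over $\cU$. Scaling $t$ to $0$ shows that the projection
$\Omega \to \cL^\circ$ induces the map \eqref{eq-pairs} on fundamental groups. The
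projection is smooth, and its fibers $\Omega_\la$ are Zariski open in $\C$.

We check that the fibers are non-empty outside codimension $2$. Sections $g$ with two
singular points away from $z$ have codimension at least $2$, since two given points
impose six conditions. So we may assume that the curve $g = 0$ is reduced. If
$\Omega_\la$ is empty then $(z,f,g)$ lies in the proper closed subset
$\cV^\circ \setminus \cU$. For each such triple $h$ must also lie in a proper closed
subset, because $(z,f+h,g) \in \cU$ for general $h$ by Bertini's theorem. This gives
codimension at least $2$.

By Lemma \ref{lemma-nori}, $K$ is the image of $\pi_1(\Omega_\la)$ for all $\la$ in a
dense open subset of $\cL$. We will take $\la$ close to a special point $\la_0$.

\emph{Step 3. The special pencil.}
Choose a point $o \in S$ with maximal ideal $\mathfrak m$, local coordinates $u,v$ and
a local trivialization of $L$. Let $z_0$ have ideal $(u,v^2)$, and note that
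$\mathfrak m^4 \subset I_{z_0}^2$. Choose sections with
\[ f_0 \equiv u, \qquad g_0 \equiv v^2, \qquad h_0 \equiv u^2 \pmod{\mathfrak m^4} \]
which are otherwise general. Then $\la_0 = (z_0,f_0,g_0,h_0)$ lies in $\cL$.

By Bertini's theorem the curve $\{g_0 = 0\} \setminus \{o\}$ is smooth. On it $h_0$
has only simple zeros, at which $f_0 \neq 0$. Moreover the function $-f_0/h_0$ on this
curve has finitely many critical points, which are non-degenerate and have distinct
values. Indeed, by our assumption on $L$ a degenerate critical point at a given place
imposes two conditions on $f_0$, and two critical points with equal values at given
places impose three.

\emph{Step 4. The pencil near infinity.}
Put $\tau = 1/t$ and consider the common zeros of $\tau f + h$ and $g$ for
$(\la,\tau)$ near $(\la_0,0)$. Those away from $o$ remain simple, by Step 3.

Near $o$ we use $f$ and $v$ as coordinates, and from now on write $u = f$. Then
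$I_z = (u,g)$. Since $h \in I_z^2$ we have $h \equiv \alpha u^2$ modulo $g$, where
$\alpha$ is holomorphic in $(u,v,\la)$ and equals $1$ at $(0,0,\la_0)$. So the zero
scheme is
\[ u(\tau + \alpha u) = g = 0. \]
For $\tau \neq 0$ it is the disjoint union of $z$ and a second subscheme $z'$ of
length $2$. The latter lies on the curve $\tau + \alpha u = 0$, which we write as
$u = \tau\eta(v,\la,\tau)$ with $\eta(0,\la_0,0) = -1$.

The function $v \mapsto g(\tau\eta,v)$ has a unique critical point near $0$, and it is
non-degenerate. Write its critical value as
\[ a(\la) + \tau\, c(\la,\tau), \]
with $a$ and $c$ holomorphic. Then $z$ is non-reduced exactly when $a = 0$, and $z'$ is
non-reduced exactly when $a + \tau c = 0$. Differentiating in $\tau$ shows that
$c(\la,0)$ is the value of $\eta\,\partial g/\partial u$ at the critical point. In
particular $a$ and $c$ vanish at $(\la_0,0)$.

Perturbing $g$ by a section which does not vanish at $o$ changes $a$ to first order.
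This perturbation lifts to $\cL$, since $\cL \to V^2$ is a submersion. Replacing $g$
by $g + \epsilon f$ leaves $a$ unchanged and changes $c$ to first order. Hence
$\tau$, $a$ and $c$ are part of a coordinate system centered at $(\la_0,0)$. In a small
polydisc $N_\infty$ for these coordinates, $\Omega$ is the set
\[ \tau\, a\, (a + \tau c) \neq 0. \]
This condition is invariant under scaling $\tau$, $a$ and $c$ with weights $1$, $2$ and
$1$. So $\Omega \cap N_\infty$ is homotopy equivalent to the subset of $\C^3$ defined
by the same condition. The functions $\tau$, $a$ and $a + \tau c$ identify that subset
with $(\C^*)^3$. We conclude that $\pi_1(\Omega \cap N_\infty)$ is abelian.

\emph{Step 5. The rest of the pencil.}
Choose $T$ larger than the absolute values of the critical values in Step 3, and so
large that $N_\infty$ contains $\{\la_0\} \times \{|\tau| \leq 1/T\}$. Let $N$ be a
small polydisc around $\la_0$ in $\cL$, with $a$ as one of its coordinates, such that
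$N_\infty$ contains $N \times \{|\tau| \leq 1/T\}$.

If $N$ is small enough, then for $\la \in N$ and $|t| \leq T$ the zeros of $(f+th,g)$
other than $z$ stay outside a fixed neighborhood of $o$. They are simple unless $t$ is
one of the critical values of $-f/h$ on $g = 0$ which continue those of Step 3. By the
implicit function theorem these values depend holomorphically on $\la$ and remain
distinct. So there is a homeomorphism
\begin{equation}\label{eq-product}
\Omega \cap (N \times \{|t| \leq T\}) \cong (N \setminus \{a = 0\}) \times F,
\end{equation}
where $F$ is the disc $|t| \leq T$ with finitely many points removed. It may be taken
to be the identity along $|t| = T$.

Now choose a general $\la \in N$ and use $(\la,T)$ as base point. Let $\ga$ be the loop
around $a = 0$ in $(N \setminus \{a=0\}) \times \{T\}$. By van Kampen's theorem
$\pi_1(\Omega_\la)$ is generated by loops in $|t| \leq T$ and loops in $|t| \geq T$.
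The former commute with $\ga$ by \eqref{eq-product}. The latter commute with $\ga$ by
Step 4, as they lie in $\Omega \cap N_\infty$ together with $\ga$. So $\ga$ commutes
with $K$.

Finally, the map $N \to V^2$ sending $\la$ to $(f+Th,g)$ is a submersion, and the
preimage of $\Sigma$ is $\{a = 0\}$. So $\Sigma$ is a hypersurface and $\ga$ is one of
its meridians.
\end{proof}

\subsection{Zariski's question}

\begin{thm}\label{thm-zariski}
There is an irreducible curve $C \subset \PP^2$ such that $\pi_1(\PP^2 \setminus C)$ is
infinite and has finite profinite completion.
\end{thm}
\begin{proof}
Let $S$ be a surface whose fundamental group $G$ is infinite and invisible, as in
Theorem \ref{thm-main}. Choose $L$ as above, such that in addition $K_S + 2L$ is ample.
This is the first Chern class of $T^*S \otimes L$, so the generator of
$H^1(GL_2(\C);\Q)$ has non-zero transgression in $\Fr \to S$. Hence
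$H^1(\Fr;\Q) = 0$. By Lemma \ref{lemma-schur} the group $A$ has a normal invisible
subgroup $A_0$ of finite index, and $A_0$ surjects onto $G$.

We claim that the image of $\mu$ contains $A_0^d$. Let $P$ be the intersection of this
image with $A_0^d$. It has finite index in the image. Since $\cU$ is connected, the
surjectivity of \eqref{eq-pairs} holds for every choice of two zeros. So the projection
of $P$ to any two factors has finite index in $A_0^2$, and is therefore all of $A_0^2$.

Fix an index $i$. For each $j \neq i$ the group $P$ contains elements with trivial
$j$-th coordinate and arbitrary $i$-th coordinate. An iterated commutator of such
elements, one for each $j$, has all coordinates trivial except the $i$-th. Since $A_0$
is perfect, these commutators generate the $i$-th factor. This proves the claim.

Now let $\Pi = \pi_1(\PP(V^2) \setminus \PP(\Sigma))$. It is the quotient of $\pi_1(U)$
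by the central loop $\sigma$ given by scalar multiplication. This loop does not move
the zeros, so the monodromy in $G \wr \Sym_d$ factors through $\Pi$. Its image contains
$G^d$, and thus $\Pi$ is infinite.

By Theorem \ref{thm-central}, $\Pi$ is a central extension of
$\mathrm{im}(\mu)/\langle\mu(\sigma)\rangle$. The latter group has finite profinite
completion, since the image of $A_0^d$ is invisible and has finite index. The
abelianization of $\Pi$ is cyclic of order $\deg\Sigma$, because $\Sigma$ is
irreducible. So $\widehat\Pi$ is finite by Lemma \ref{lemma-schur}.

Let $C$ be a general plane section of $\PP(\Sigma)$. It is irreducible by Bertini's
theorem, and $\pi_1(\PP^2 \setminus C) = \Pi$ by Theorem \ref{thm-lefschetz}.
\end{proof}

\begin{rk}
We have not estimated the degree of $C$. It depends on the index of $W$ in $\Ga$, for
which Theorem \ref{thm-margulis} gives no bound.
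\end{rk}

\section{Examples}\label{sect-eg}

In this section $X$ denotes a variety as in Theorem \ref{thm-main}.

\begin{eg}
By Proposition \ref{propn-morita}, $\HM(X;\C)$ is the category of perfect modules over
$C^*(X;\C)$. By formality \cite{DGMS} it is then also the category of perfect modules
over the cohomology ring. Every flat bundle on $X$ is trivial. By \cite{Simpson} so is
every polystable Higgs bundle with vanishing rational Chern classes. Thus the Betti, de
Rham and Dolbeault moduli spaces of $X$ are single points in every rank.
\end{eg}

\begin{eg}
Since the universal cover of $X$ is Stein, it contains no compact curve. So for every
non-constant map from a smooth projective curve to $X$, the image on fundamental groups
is infinite. Of the two Shafarevich maps of \cite{Kollar}, the one defined by $\pi_1(X)$
is therefore birational, while the one defined by the \'etale fundamental group is
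constant.
\end{eg}

\begin{eg}
The invisible CAT(0) groups $G_m$ of Theorem \ref{thm-orbifold} are themselves
fundamental groups of smooth projective surfaces. Indeed, the variety
$(C_m \times (\C^3 \setminus \{0\}))/\C^*$ is smooth. It is a bundle over $\cY_m$ with
simply connected fiber, so it has fundamental group $G_m$. Its complement in
$\Proj R_m[t_1,t_2,t_3]$ has codimension $3$, and Theorem \ref{thm-lefschetz} applies to
a general surface section.
\end{eg}

\begin{eg}
Let $C$ be as in Theorem \ref{thm-zariski}. Finitely generated linear groups are
residually finite, so all finite dimensional representations of
$\pi_1(\PP^2 \setminus C)$, over all fields, factor through one finite group. The
corresponding finite cover is a smooth affine surface with infinite invisible
fundamental group. In particular $\HM(\PP^2 \setminus C;\C)$ is generated by a single
local system, by the criterion of \cite[Section 4.4]{Holstein}.
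\end{eg}

\end{document}
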